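\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\go}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\gp}{\varphi}
\newcommand{\gep}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title[Self-avoiding semiflexible heteropolymers]{Semiflexible heteropolymers with excluded volume in dimension four and above}
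\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a semiflexible heteropolymer, built from random rotations, under the condition that a thin tube around it does not intersect itself. The backbone of the chain is {\sl quenched}, and it need not be close to a homogeneous one. For every backbone we prove that the mean square end-to-end distance of $N$ bonds is of order $N$ in dimension $d\ge5$ and of order $N(\log N)^{1/4}$ in the critical dimension $d=4$, and that the rescaled chain is close to a Brownian motion run with a deterministic clock. A quenched invariance principle follows for ergodic disorder if $d\ge5$, and for mixing disorder if $d=4$. The logarithmic exponent comes from a maximum principle for the inhomogeneous flow of the diffusivity and of the effective excluded volume.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Heteropolymers and excluded volume}
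A polymer like DNA is stiff over many monomers, and the way it tends to bend depends on its sequence. Caravenna, Giacomin and Gubinelli \cite{CGG} describe both features by rotations. The thermal noise is a sequence $r_1,r_2,\dots$ of independent elements of $SO(d)$ with law $Q$, and the {\sl backbone} is a fixed sequence $\go=(\go_j)$ in $SO(d)$. Given an initial frame $R\in SO(d)$, one sets
\begin{equation}
\gp_j:=R\,\go_1r_1\cdots\go_jr_j,\qquad v_j:=\gp_je^d,\qquad X_n:=v_1+\dots+v_n,
\end{equation}
where $e^d$ is the last coordinate vector. It is proved in \cite{CGG} that, for almost every realization of a stationary ergodic $\go$, the diffusively rescaled chain converges to a Brownian motion with variance
\begin{equation}\label{eq:sigma0}
\sigma_0^2=\frac1d+\frac2d\sum_{k\ge1}\bbE\,\bE\,\langle e^d,\go_1r_1\cdots\go_kr_k\,e^d\rangle .
\end{equation}
Here $\bE$ and $\bbE$ average over the noise and over the disorder, respectively.

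This chain is {\sl ideal}: it can pass through itself. The authors of \cite{CGG} single out excluded volume as the ingredient that a realistic model should contain, and they stress its difficulty. We include it here for $d\ge4$, which is the whole range of dimensions where a Brownian limit is expected.

The $i$-th {\sl bond} is the segment $[X_{i-1},X_i]$. Fix a thickness $a>0$. We denote by $\bP^\go_N$ the law of the first $N$ bonds, conditioned on the event
\begin{equation}
\text{bonds $i$ and $j$ are at distance at least $a$ whenever $|i-j|\ge2$},
\end{equation}
and we set $V^\go(N):=\frac1d\bE_N^\go|X_N|^2$. Both $X$ and $V^\go$ are extended to $[0,\infty)$ by linear interpolation.

\begin{assumption}\label{ass}
The law $Q$ has a density $q$ with respect to the Haar measure, and $0<q_-\le q\le q_+<\infty$.
\end{assumption}

This covers the Boltzmann weight of any bounded bending and twisting energy. No symmetry of $Q$ is required.

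\subsection{Arbitrary backbones}
Our main result makes no assumption on $\go$. Let $B$ be a standard Brownian motion in $\R^d$.

\begin{theorem}\label{th:main}
Let $d\ge4$ and let Assumption~\ref{ass} hold. There are $a_0>0$ and $C<\infty$, depending only on $d$ and $q_\pm$, such that for $0<a\le a_0$ and all $\go$, $R$ and $N\ge1$,
\begin{equation}\label{eq:main}
\frac1C\le\frac{V^\go(N)}{N\,(1+a^2\log N)^{1/4}}\le C\quad\text{if }d=4,\qquad\quad
\frac1C\le\frac{V^\go(N)}{N}\le C\quad\text{if }d\ge5 .
\end{equation}
Moreover, under $\bP_N^\go$, the Prokhorov distance between the laws on $C([0,1])$ of
\begin{equation}\label{eq:clock}
t\mapsto\frac{X_{Nt}}{\sqrt{V^\go(N)}}\qquad\text{and}\qquad t\mapsto B\Big(\frac{V^\go(Nt)}{V^\go(N)}\Big)
\end{equation}
tends to zero as $N\to\infty$, uniformly in $\go$ and $R$.
\end{theorem}

\subsection{The Brownian scaling for disordered backbones}
When $\go$ is random, the clock in \eqref{eq:clock} becomes linear. We call a stationary sequence {\sl polynomially mixing} if its coefficients of absolute regularity are $O(n^{-c})$ for some $c>0$. Independent sequences and finite irreducible aperiodic Markov chains are examples.

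\begin{theorem}\label{th:quenched}
Let Assumption~\ref{ass} hold, let $a\le a_0$, and let $\go$ be stationary.
\begin{enumerate}
\item If $d\ge5$ and $\go$ is ergodic, there is a non-random $\sigma>0$ such that, for almost every $\go$ and every $R$, the process $N^{-1/2}X_{N\cdot}$ converges in law under $\bP^\go_N$ to $\sigma B$. As $a\to0$ we have $\sigma\to\sigma_0$.
\item If $d=4$ and $\go$ is polynomially mixing, the same convergence holds for the process $N^{-1/2}(\log N)^{-1/8}X_{N\cdot}$. As $a\to0$ we have
\begin{equation}\label{eq:amplitude}
\sigma^8\sim\frac{8}{3\pi^2}\,a^2\sigma_0^4 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{rem}
The only small parameter is the thickness. It does not depend on $N$ or on the disorder, and self-avoidance is strict. We do not treat thick chains or $d\le3$, and we do not know whether ergodicity suffices in part (2).
\end{rem}

\subsection{On earlier work and on the method}
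For homogeneous walks in $d\ge5$, diffusive behavior was proved with the lace expansion by Brydges and Spencer \cite{BS} and by Hara and Slade \cite{HS}; see \cite{ABR} for a model in continuous space. The exponent $1/4$ in $d=4$ is a classical prediction \cite{dG,Du}. It was established for a hierarchical walk in \cite{BI}. For the weakly self-avoiding walk on $\Z^4$, the corresponding corrections to the susceptibility and to correlation lengths were proved in \cite{BBS,BSTW}. The conjecture of a Brownian limit in $d=4$ is discussed in the survey \cite{Hu}. For the displacement in lower dimensions see \cite{DH,APPP}. All of these results concern homogeneous chains. A quenched backbone destroys translation invariance along the chain, and with it the generating functions in the length.

We impose the constraints in order of increasing distance along the chain, and we follow two local quantities: the diffusivity $D(i)$ near bond $i$, and the effective excluded volume $u(i,j)$ between bonds $i$ and $j$. For a homogeneous chain in $d=4$, with $t$ the logarithm of the range reached, they evolve to leading order by
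\begin{equation}\label{eq:ode}
\frac{\dd D}{\dd t}=\frac{u}{4\pi^2D},\qquad\frac{\dd u}{\dd t}=-\frac{u^2}{2\pi^2D^2}.
\end{equation}
Thus $uD^2$ is conserved and $D^4$ grows linearly. For a heteropolymer the equations couple different places, and the inhomogeneity need not fade. The key observation is that, after suitable averaging and up to summable errors,
\[
(\sup u)(\sup D)^2\ \text{ decreases}\qquad\text{and}\qquad(\inf u)(\inf D)^2\ \text{ increases}.
\]
This forces the exponent $1/4$ for every backbone.

Several ingredients are borrowed. Walks with finite memory were used by Kesten \cite{Ke} and Slade \cite{Sl}. Counting intersections through the first one is classical \cite{La}. The induction in Lemma~\ref{lem:comp} is modeled on the local lemma \cite{EL}. Flows for several species of monomers appear in the physics literature \cite{JLB}.

Section~\ref{sec:memory} treats chains with finite memory and settles the induction for $d\ge5$. Section~\ref{sec:flow} deals with $d=4$, and the theorems are deduced in Section~\ref{sec:end}. Facts on the ideal chain are collected in Appendix~\ref{app}.

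\section{Chains with finite memory}\label{sec:memory}

\subsection{General notations}
We fix $\go\in SO(d)^\Z$ and set $\beta:=a^2$. Intervals are intervals of $\Z$, whose elements label bonds. From now on the ideal chain on a finite interval $I$ is the law of $(\gp_i)_{i\in I}$ with density $\prod_{i-1,i\in I}q(\go_i^{-1}\gp_{i-1}^{-1}\gp_i)$ with respect to the product of Haar measures. We write $X_J:=\sum_{i\in J}v_i$, and $X_J^*$ for the maximum of $|X_{J'}|$ over the intervals $J'\subset J$.

A {\sl pair} is $e=(i,j)$ with {\sl range} $|e|:=j-i\ge2$. We identify it with $[i,j]$ when we say that it meets an interval or lies in one. The {\sl contact} $C_e$ is the event that bonds $i$ and $j$ are at distance less than $a$. Given $v_i$ and $v_j$, it confines $X_j-X_i$ to the $a$-neighborhood of a parallelogram, of volume $O(\beta)$.

Let $\Gamma$ be a set of pairs. We denote by $Z_I^\Gamma$ the probability that the ideal chain on $I$ has no contact in $\Gamma$, and by $\bP_I^\Gamma$ the corresponding conditional law. Only pairs lying in $I$ count. This law is invariant under global rotations, so each $X_J$ is centered and isotropic. Let
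\[
\chi(\Gamma):=\sup Z_{I_1}^\Gamma Z_{I_2}^\Gamma\big/Z^\Gamma_{I_1\cup I_2},
\]
the supremum being over adjacent intervals. Then, as measures,
\begin{equation}\label{eq:cut}
\bP^\Gamma_{I_1\cup I_2}\le q_+\,\chi(\Gamma)\;\bP^\Gamma_{I_1}\otimes\bP^\Gamma_{I_2}.
\end{equation}
Applying \eqref{eq:cut} will be called {\sl cutting} the chain.

Let $I=I_-\cup G\cup I_+$ be a partition into consecutive intervals; we call $G$ a {\sl gap}. Multiply the factors $q$ involving a frame of $G$ by the indicators of $C_e^c$ for the $e\in\Gamma$ that meet $G$. Integrate over the frames of $G$ and divide by $Z_G^\Gamma$. This gives a function $\kappa_G(\eta,\zeta)\le q_+^2$ of the configurations on $I_-$ and $I_+$. We measure its distance from a product by
\[
\mu^\Gamma(G):=\sup\big|\kappa_G(\eta,\zeta)\kappa_G(\eta',\zeta')-\kappa_G(\eta,\zeta')\kappa_G(\eta',\zeta)\big|,
\]
the supremum being also over $I$.

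Finally, $f_J$ is the conditional density of $X_J$ given the frames outside $J$, and $g_V$ is the centered Gaussian density on $\R^d$ with covariance $V$ times the identity. If all ranges in $\Gamma$ are at most $\tau$, then $f_J$ depends only on the frames within distance $\tau$ of $J$. In that case gaps separated by $\tau$ bonds are conditionally independent given the remaining frames.

\subsection{Scales and decoupling}
Let $b:=1000d$ and $\gamma:=10^{-3}/(bd)$. Starting from $T_0:=1/\beta$ and $\tau_0:=\lceil T_0^\gamma\rceil$, define
\[
\gl_k:=\lceil T_k^\gamma\rceil,\qquad\tau_{k+1}:=\gl_k\tau_k,\qquad T_k:=\beta^{-1}+\log(\tau_k/\tau_0).
\]
Put $D_k:=(\beta T_k)^{1/4}$ if $d=4$, and $D_k:=1$ if $d\ge5$. Over $O(\gl_k^2)$ consecutive levels, $T_k$ and $D_k$ change by a factor $1+O(T_k^{-1/2})$ and $\gl_k$ changes by at most one. We therefore write $T$, $D$, $\gl$ without index.

Let $\Gamma_0:=\emptyset$ and $\Gamma_k:=\{e:|e|\le\tau_k\}$ for $k\ge1$. A superscript $k$ stands for $\Gamma_k$, and
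\[
V_k(J):=\tfrac1d\bE^k_J|X_J|^2 .
\]
The probability of a contact outside $\Gamma_k$ will be at most of order $\pi_k$, where $\pi_0:=\beta^{1/4}$ and $\pi_k:=\beta(D\tau_k)^{-d/2}$ for $k\ge1$. Note that $\tau_k^2\pi_k\le T^{-1/2}$ for $k\ge1$. Hence, for small $a$,
\begin{equation}\label{eq:eps}
\gep_k:=\gl^{4b}\tau_k^2\pi_k\le\delta/\gl,\qquad\text{where }\delta:=T^{-1/5}.
\end{equation}
If $d\ge5$, then in addition $\sum_k\gep_k\to0$ as $a\to0$.

We shall choose large constants in the order
\[
K,\quad C_0,\quad L_0,\quad A,\quad p,\quad L,\quad M,
\]
and take $a$ small at the very end, so that $T$ and $\gl$ are large. {\sl In an exponent of $T$}, the letter $C$ denotes a constant depending only on $d$ and $C_0$. Elsewhere $c$, $C$ and $O(\cdot)$ may depend on the whole list and on $q_\pm$, but not on $a$, $k$ or $\go$. We take $A\ge C+20$ for all such exponents $C$, then an even integer $p\ge30A/\gamma$, and then $L\ge10L_0(3A+p)$.

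We say that $\Gamma$ is {\sl $\tau$-mixing} if its ranges are at most $\tau$, if $\chi(\Gamma)\le T^{C_0+2}$, and if
\[
\mu^\Gamma(G)\le T^{-|G|/(L_0\tau)}\qquad\text{whenever }|G|\ge L_0\tau .
\]

\begin{lemma}\label{lem:mix}
Let $\Gamma$ be $\tau$-mixing and let $r\ge4L_0$.
\begin{enumerate}
\item[(i)] (Mixing.) If $I=I_-\cup G\cup I_+$ and $|G|\ge r\tau$, the marginal of $\bP_I^\Gamma$ on $I_-\cup I_+$ differs from the product of its marginals on $I_-$ and $I_+$ by at most the measure $T^{C-r/L_0}\,\bP^\Gamma_{I_-}\otimes\bP^\Gamma_{I_+}$.
\item[(ii)] (Screening.) Let $\chi(\Gamma')\le T^{C_0+2}$. Suppose that the $r\tau$-neighborhood of $J$ has the same intersection with $I$ and $I'$, and is met by the same pairs of $(I,\Gamma)$ and of $(I',\Gamma')$. Then the marginals of $\bP_I^\Gamma$ and $\bP_{I'}^{\Gamma'}$ on $J$ differ by at most $T^{C-r/(3L_0)}\,\bP_J^\Gamma$.
\end{enumerate}
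\end{lemma}

\begin{proof}
(i) The marginal has density $z\kappa_G$ with respect to $\bP_{I_-}\otimes\bP_{I_+}$, where $z\le\chi^2$. Multiply the expression defining $\mu(G)$ by $z^2$ and integrate over $\eta'$ and $\zeta'$.

(ii) Enlarge $J$ by $\tau$ on each side and flank it by gaps $G_\pm$ of length $\lceil r\tau/3\rceil$. If $I$ ends too early on one side, extend $J$ to that end and omit the gap. By \eqref{eq:cut} it suffices to treat the enlarged $J$.

The two marginals have densities proportional to $h_-h_+$ and $h'_-h'_+$ with respect to $\bP_J$. Here $h_\pm$ and $h'_\pm$ are averages of the same kernel $\kappa_{G_\pm}$ over its outer argument, and the normalizing constants are at least $T^{-C}$. We have
\[
|h_\pm(\zeta)h'_\pm(\zeta')-h'_\pm(\zeta)h_\pm(\zeta')|\le\mu(G_\pm).
\]
So the same expression formed with $h_-h_+$ and $h'_-h'_+$ is $O(\mu(G_-)+\mu(G_+))$. Integrate it over $\zeta'$.
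\end{proof}

In particular the local limit $\bP^\Gamma_\Z$ exists when $\Gamma$ is $\tau$-mixing.

\subsection{An inductive condition}
We shall prove by induction that the following holds for every $k\ge0$.

\begin{hypothesis}[$H_k$]\label{hyp}
For all intervals $J\subset I$:
\begin{enumerate}
\item[(a)] $\chi(\Gamma_k)\le T^{C_0}$, and $K^{-1}\le V_k(J)/(D|J|)\le K$ if $|J|\ge\tau_{k+1}/10$.
\item[(b)] $\Gamma_k$ is $\tau_k$-mixing and, for $J'$ adjacent to $J$,
\[
\big|\bE_I^k|X_J|^2-dV_k(J)\big|+\big|V_k(J\cup J')-V_k(J)-V_k(J')\big|\le CD\tau_k .
\]
\item[(c)] $\bE_I^k(X_J^*)^p\le M^p\big(D(|J|+\tau_{k+1})\big)^{p/2}$ if $|J|\le\tau_{k+b}$.
\item[(d)] If $\tau_{k+1}/10\le|J|\le\tau_{k+b}$ and $V=V_k(J)$, then
\[
\bE_I^k\Big(V^{d/2}\|f_J-g_V\|_\infty-(\tau_k/|J|)^{1/9}\Big)_+\le T^{-A}.
\]
\end{enumerate}
\end{hypothesis}

The expectation in (d) allows for the rare surroundings that trap the chain. The next lemma shows that a bounded number of further levels of constraints is locally a small perturbation, however long the chain is.

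\begin{lemma}[Comparison]\label{lem:comp}
Assume $H_0,\dots,H_h$. Let $h<k\le h+b$ and $\Gamma_h\subset\Gamma\subset\Gamma_k$. Then:
\begin{enumerate}
\item[(i)] $\chi(\Gamma)\le T^{C_0+1}$.
\item[(ii)] If $J\subset I$ and $|J|\le\tau_{k+b+1}$, then $\bP_I^\Gamma\le(1+\delta)\bP_I^h+T^{-\sqrt\gl}\,\bP_J^h$ on the events determined by $J$.
\item[(iii)] $\Gamma$ is $\tau_k$-mixing.
\item[(iv)] $\bE_I^\Gamma\|f_J\|_\infty\le C(D|J|)^{-d/2}$ if $\tau_{h+1}/10\le|J|\le\tau_{h+b}$. Consequently $\bP_I^\Gamma(C_e)\le C\pi_{h+1}$ if $|e|>\tau_{h+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the pairs of $\Gamma\setminus\Gamma_h$ {\sl new}, and put $\tau:=\tau_k$. We use induction on $h$. By (iv) for $h-1$, or by Appendix~\ref{app} if $h=0$, a new contact has probability at most $C\pi_h$ under every $\bP^h_I$. By \eqref{eq:eps}, these bounds add up to at most $\delta/10$ over the new pairs meeting an interval of length $3\tau_{k+b+1}$.

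\smallskip
(i) and (ii). We may assume that there are finitely many new pairs, and we use induction on their number. Remove one of them. By (ii) for the smaller set, its contact has probability at most $1/2$. So (i) for the smaller set gives the preliminary bound $\chi(\Gamma)\le2T^{C_0+1}$.

Let $\Gamma'$ be obtained by deleting the new pairs that meet the $\tau$-neighborhood of $J$. If $\Gamma'\ne\Gamma$, then (ii) for $\Gamma'$, applied to each deleted pair, gives $Z_I^\Gamma\ge(1-\delta/2)Z_I^{\Gamma'}$. In any case, therefore, $\bP_I^\Gamma\le(1+\delta)\bP_I^{\Gamma'}$. By screening, $\bP_I^{\Gamma'}$ and $\bP^h_I$ differ on $J$ by at most $T^{C-c\gl}\bP_J^h$. This proves (ii).

For (i), define $\Gamma'$ in the same way around the junction of $I_1$ and $I_2$. The ratio defining $\chi(\Gamma)$ is at most twice the corresponding ratio for $\Gamma'$. The inverse of the latter is the expectation, under $\bP^{\Gamma'}_{I_1}\otimes\bP^{\Gamma'}_{I_2}$, of a bounded function of the frames within $\tau_h$ of the junction. By screening and $H_h$(a) it is at least $T^{-C_0}-T^{C-c\gl}$. This proves (i).

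\smallskip
(iii) Let $n$ be a constant, and suppose first that $6n\tau\le|G|\le18n\tau$. A union bound gives $Z_G^\Gamma\ge Z_G^h/2$. Choose gaps $G_1,\dots,G_n\subset G$ of length $\tau$, at distance at least $4\tau$ from each other and $2\tau$ from the ends of $G$.

The expression defining $\mu^\Gamma(G)$ is an integral over two copies of the frames of $G$. Let $B_j$ be the indicator that, in at least one copy, a new pair meeting $G_j$ is in contact. These pairs enter through the factor
\[
\prod_{j=1}^n(1-B_j)=\sum_{j=1}^n(-1)^{j-1}B_1\cdots B_{j-1}\prod_{i>j}(1-B_i)+(-1)^nB_1\cdots B_n .
\]
In the $j$-th term no new constraint meets $G_j$, and the factors to the right of $G_j$ are symmetric in the two copies. Exchanging $\zeta$ and $\zeta'$ thus amounts to exchanging the two copies to the right of $G_j$. Integrating over $G_j$ first, we bound this term by $T^C\mu^h(G_j)\le T^{C-c\gl}$. By mixing under $\bP_G^h$, the last term contributes at most $C(2\delta)^n+T^{C-c\gl}$. So $\mu^\Gamma(G)\le T^{-4C_0-5}$ for a suitable $n=n(C_0)$.

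Next suppose that $G$ consists of $G'$ and $G''$ separated by an interval $S$ of length $\tau$. Then
\[
\kappa_G(\eta,\zeta)=z\int\kappa_{G'}(\eta,\cdot)\,\kappa_{G''}(\cdot,\zeta)\,\dd\bP_S^\Gamma,\qquad z\le\chi(\Gamma)^2 .
\]
The Cauchy--Binet formula gives $\mu(G)\le\chi^4\mu(G')\mu(G'')$. Splitting a long gap into gaps of the kind just treated, we obtain (iii) with $L_0=24n$.

\smallskip
(iv) Apply (ii) to the $\tau$-neighborhood of $J$, and write it as an inequality between the joint densities of $X_J$ and of the frames around $J$. Take the supremum over the value of $X_J$, integrate, and use $H_h$(a,d). For the last claim take $J$ strictly between the endpoints of $e$.
\end{proof}

\subsection{Moments and the local limit theorem}

\begin{lemma}\label{lem:clt}
Assume $H_h$ for all $h<k$. Then $H_k$(b) holds. If $H_k$(a) holds too, then so do $H_k$(c) and $H_k$(d).
\end{lemma}

\begin{proof}
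Put $\tau:=\tau_k$. By comparison with level $k-1$, or by Appendix~\ref{app} if $k=0$, the set $\Gamma_k$ is $\tau$-mixing and a block $\Delta$ satisfies
\begin{equation}\label{eq:block}
\bE_I^k(X_\Delta^*)^p\le(3M)^p(D\tau)^{p/2}\ \text{ if }|\Delta|\le\tau,\qquad
\bE_I^k|X_\Delta|^2\le3dKD\tau\ \text{ if }|\Delta|=\tau .
\end{equation}

(b) Expand the squares over blocks of length at most $\tau$. By mixing, two blocks at distance $r\tau$ have covariance at most $CD\tau\min(1,T^{C-r/L_0})$. If both are at distance $r'\tau$ or more from the ends of $J$, then by screening their covariances under $\bP_I^k$ and $\bP_J^k$ differ by at most $CD\tau\min(1,T^{C-r'/(3L_0)})$. Summing these bounds gives (b).

\smallskip
(c) Expand the $p$-th moment of a sum over $n\le T$ consecutive blocks of length $\tau$. In each term, group the $p$ blocks into clusters by joining those at distance less than $L\tau$. By mixing the expectation factorizes over the clusters, and by the choice of $L$ all the errors add up to at most $(D\tau)^{p/2}$. A cluster with a single factor gives zero, and there are $O(n^j)$ terms with $j$ clusters. If $j=p/2$, only second moments occur. By \eqref{eq:block} the moment is therefore at most
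\begin{equation}\label{eq:ros}
C'\big(n^{p/2}+M^pn^{p/2-1}\big)(D\tau)^{p/2},
\end{equation}
where $C'$ does not depend on $M$.

We recall M\'oricz's inequality \cite[Theorem~1]{Mo}. If the $p$-th moments of all sums of consecutive terms are bounded by a power $\alpha>1$ of a superadditive function, then so is the $p$-th moment of the maximal partial sum, up to a factor depending on $\alpha$ and $p$. The square root of \eqref{eq:ros} is superadditive in $n$, and oscillations inside the blocks contribute at most $n(3M)^p(D\tau)^{p/2}$. Hence \eqref{eq:ros}, with a larger $C'$, bounds $\bE(X_J^*)^p$ whenever $|J|\le n\tau$. Take $n=\lfloor|J|/\tau\rfloor+\gl$. We obtain (c) if $M^p\ge2C'$ and $a$ is so small that $\gl\ge M^p$.

\smallskip
(d) Let $n:=|J|/\tau$ and $\theta:=1/(8(d+3))$, and let $\psi$ be the characteristic function of $f_J$. We estimate the integral of $|\psi(\xi)-e^{-V|\xi|^2/2}|$.

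{\sl Low frequencies: $|\xi|\sqrt V\le n^\theta$.} Remove a layer of $L\tau$ bonds at each end of $J$. By \eqref{eq:block}, the layers have displacement at most $n^{1/4}\sqrt{D\tau}$, except with probability $T^{-2A}$. By mixing, conditioning on the frames outside $J$ changes the law of the remaining interval by $O(T^{-2A})$ in expected total variation.

Split this interval into about $\sqrt n$ pieces of comparable lengths, separated by $L\tau$ bonds. The sum over the separators has $L^2$ norm $O(n^{1/4}\sqrt{D\tau})$. The pieces are independent up to $\sqrt n\,T^{-2A}$ in total variation. By (b) their variances add up to $V(1+O(n^{-1/2}))$, and \eqref{eq:ros} controls their third moments. Taylor expansion of their characteristic functions gives
\[
|\psi(\xi)-e^{-V|\xi|^2/2}|\le C(1+|\xi|\sqrt V)^3n^{-1/4}+U,\qquad\bE U\le CT^{-2A},
\]
with $U$ not depending on $\xi$. The integral is at most $CV^{-d/2}(n^{-1/8}+n^{d\theta}U)$.

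{\sl High frequencies.} Choose gaps $G_1,\dots,G_{p+2}\subset J$, from left to right, of length $\lceil\tau n^{1-\theta}\rceil$ and at mutual distance at least $L\tau$. Let $\psi_j$ be the characteristic function of $f_{G_j}$. By conditional independence, $|\psi|$ is at most the conditional expectation of $\prod_j|\psi_j|$. Let $S_j$ be the supremum of $|\psi_j|$ over the high frequencies. We claim that
\begin{equation}\label{eq:high}
\bE S_j\le\gl^{-1/10},\qquad\bE\|f_{G_j}\|_\infty\le TV^{-d/2}.
\end{equation}
For $k=0$ this follows from \eqref{eq:ideal}. For $k\ge1$ we have $\tau_k\le|G_j|\le\tau_{k-1+b}$, so the second bound follows from Lemma~\ref{lem:comp}(iv). For probability densities, $\|f-g\|_1\le2\int\min(g,\|f-g\|_\infty)$. Thus, by $H_{k-1}$(d), at level $k-1$ the expected $L^1$ distance of $f_{G_j}$ from a Gaussian density is $O(\gl^{-1/9}\log^d\gl)$. Passing to level $k$ adds $O(\delta)$, by Lemma~\ref{lem:comp}(ii). The transform of this Gaussian is at most $e^{-cn^\theta}$ at high frequencies. This proves \eqref{eq:high}.

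By Plancherel's identity, $\int|\psi_{p+1}\psi_{p+2}|\le C(\|f_{G_{p+1}}\|_\infty+\|f_{G_{p+2}}\|_\infty)$. Cut the chain midway between $G_p$ and $G_{p+1}$, and apply mixing to $S_1\cdots S_p$. The expected integral of $|\psi|$ over the high frequencies is then at most
\[
T^C\big(\gl^{-p/10}+T^{-2A}\big)V^{-d/2}.
\]
The Gaussian contributes $O(e^{-cn^{2\theta}}V^{-d/2})$. Fourier inversion now gives (d).
\end{proof}

\subsection{Adding one level}
Only part (a) of Hypothesis~\ref{hyp} remains. Order the pairs lexicographically by $(j-i,i)$, and write $\prec$ for this order. We pass from $\Gamma_k$ to $\Gamma_{k+1}$ one pair at a time. Just before $e$ is added, the constraints are $\Gamma(e):=\{e':e'\prec e\}$. Adding $e$ changes the expectation of a function $F$ by
\begin{equation}\label{eq:add}
-\frac{\cov(F,\mathbf 1_{C_e})}{1-\bP(C_e)},\qquad\text{where }\bP=\bP_I^{\Gamma(e)}.
\end{equation}
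We set $\varrho^2:=D\tau_k$.

\begin{lemma}\label{lem:crude}
Assume $H_0,\dots,H_k$. Then $\chi(\Gamma_{k+1})\le e^{\gep_k}\chi(\Gamma_k)$, and
\[
|V_{k+1}(I)-V_k(I)|\le\gep_kD|I|\qquad\text{for every }I.
\]
\end{lemma}

\begin{proof}
Put $\tau:=\tau_{k+1}$. By Lemma~\ref{lem:comp}, $\Gamma(e)$ is $\tau$-mixing and $\bP(C_e)\le C\pi_k$. Moreover,
\begin{equation}\label{eq:tail}
\bE\big[(X_J^*/(\gl^2\varrho))^p;\,C_e\big]\le T^{-A}\pi_k\qquad\text{if }|J|\le C\tau .
\end{equation}
To see this, split $J$ into $O(\gl)$ pieces of length at most $\tau_k/10$. For each piece there is a gap of length $\lceil\tau_k/10\rceil$ strictly inside $e$ and disjoint from the piece. Cut both out of the chain. By Lemma~\ref{lem:comp}(iv), integrating over the gap gives a factor $C\pi_k$. (For $k=0$ no gap is needed, since $\pi_0\ge T^{-1}$.) The maximal displacement in the piece has $L^p$ norm $O(\gl^{1/2}\varrho)$. So the left side of \eqref{eq:tail} is at most $T^C\gl^{-p/2}\pi_k$.

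Let $W$ be the $L\tau$-neighborhood of $e$ in $I$. Expand $|X_I|^2-|X_W|^2$ into terms $\langle X_\Delta,X_{\Delta'}\rangle$, with blocks of length at most $\tau$. Suppose that the block farther from $e$ is $\Delta$, at distance $r\tau\ge L\tau$. A gap of length $r\tau/3$ separates either $\Delta$ from $\Delta'\cup e$, or $\Delta\cup\Delta'$ from $e$. Since $X_\Delta$ is centered, in both cases mixing and \eqref{eq:tail} bound the covariance of this term with $\mathbf 1_{C_e}$ by $T^{C-r/(3L_0)}\pi_k\varrho^2$. Hence
\begin{equation}\label{eq:near}
\cov(|X_I|^2,\mathbf 1_{C_e})=\cov(|X_W|^2,\mathbf 1_{C_e})+O(T^{-A}\pi_k\varrho^2)=O(\gl^4\pi_k\varrho^2).
\end{equation}
There are at most $\tau|I|$ pairs to add, and the bound on $V$ follows from \eqref{eq:add}.

Now let $I=I_1\cup I_2$. Adding $e$ multiplies $Z_{I_1}Z_{I_2}/Z_I$ by
\begin{equation}\label{eq:ratio}
\frac{1-\bP_{I_m}(C_e)}{1-\bP_I(C_e)}\ \text{ if }e\subset I_m,\qquad\quad\frac1{1-\bP_I(C_e)}\ \text{ if $e$ crosses the junction}.
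\end{equation}
The logarithm of this factor is always $O(\pi_k)$. By screening it is at most $T^{C-r/(3L_0)}\pi_k$ if $e$ is at distance $r\tau\ge L\tau$ from the junction. The sum over $e$ is $O(\tau^2\pi_k)$, which is at most $\gep_k$.
\end{proof}

By Appendix~\ref{app}, $\chi(\Gamma_0)=1$ and $V_0(J)/|J|$ lies between two positive constants depending only on $d$ and $q_\pm$. If $d\ge5$, then $\sum_k\gep_k$ is small, and Lemmas~\ref{lem:clt} and~\ref{lem:crude} prove $H_k$ for all $k$.

\section{The critical dimension}\label{sec:flow}

Let $d=4$. Now $\sum_k\gep_k=\infty$, and we have to compute the leading term of \eqref{eq:add}.

\subsection{The effective excluded volume}
Take two independent copies of the chain, possibly with different constraints. Translate the second one by $x$, and integrate over $x\in\R^4$ with the Lebesgue measure. Call the resulting measure $\bQ$. A {\sl cross pair} $e=(i,j)\in\Z^2$ refers to bond $i$ of the first copy and bond $j$ of the second one. The pairs used so far will be called {\sl self pairs}. Contacts and the order $\prec$ are defined in the same way for both kinds. When no cross pair is involved, $\bQ$ just means the law of one copy.

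Let $F_e^w$ be the event that $e$ is in contact, while no pair $e'\prec e$ of the same kind with $|e'-e|_\infty\le w$ is. This event says that the vector from the end of bond $i$ to the end of bond $j$ belongs to a set $A_e^w$. The set is determined by the frames within $w$ of $i$ and of $j$. It lies in the ball of radius $3$, and its volume $|A_e^w|$ is $O(\beta)$. We define
\begin{equation}
u_e^k:=\bE_\Z^k\otimes\bE_\Z^k\,|A_e^{\tau_k}|,
\end{equation}
which is $\bQ(F_e^{\tau_k})$ for the cross pair $e$. Along with $H_k$ we shall prove that
\begin{equation}\label{eq:U}
\text{the mean of $u^k$ over any square of side $\tau_{(k-10)\vee0}$ is at most }K\beta/D^2 .
\end{equation}

The first levels are easy. Raising the memory from $\tau_k$ to $\tau_{k+1}$ changes $u_e$ by $O(\delta\beta)$, by comparison. Raising the window $w$ from $\tau_k$ to $\tau_{k+1}$ changes it by $O(\tau_{k+1}^2\beta\pi_k)$, by a union bound and Lemma~\ref{lem:comp}(iv), or \eqref{eq:u0} if $k=0$. With Lemma~\ref{lem:crude} we get, for $k\le3\gl_0^2$,
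\begin{equation}\label{eq:early}
u_e^k=u_0\big(1+O(\gl^2\delta)\big),\qquad V_k(J)=V_0(J)+O(\gl^2\delta|J|),\qquad\chi(\Gamma_k)\le2,
\end{equation}
where $u_0\sim8\beta/3$ is given by \eqref{eq:u0}. So $H_k$ and \eqref{eq:U} hold at these levels.

From now on $k\ge\gl_0$, and we assume Hypothesis~\ref{hyp} and \eqref{eq:U} up to level $k$. Let $k_0:=\lceil3/\gamma\rceil$ and
\[
k_*:=k-1000,\qquad s:=\tau_{k-10},\qquad w:=\tau_{k-200},\qquad w_0:=\tau_{k-k_0}.
\]
Thus $w_0\ll\tau_{k_*}\ll w\ll s\ll\tau_k$, and $w_0\le2\tau_k/T^3$. Since $u$ becomes much smaller than $\beta$, errors must be measured against $u$ itself. For this we use
\[
\bar u_e:=u_e^{k-k_0}+\beta T^{-2}.
\]
By Lemma~\ref{lem:crude}, $V_k(J)=V_{k_*}(J)+O(\delta D|J|)$. So $V_k$ inherits the bounds and the additivity of $V_{k_*}$, up to this error.

\subsection{Contact estimates}
Let $\cE$ be a set of at most three pairs whose endpoints lie, on each copy, in a window of length $\tau_{k+2}$. Let $\nu$ be the number of pairs in $\cE$, minus one if there is a cross pair. We say that $\cE$ is {\sl $\ell$-acyclic} if it forms a forest, without loops or multiple edges, after merging the endpoints that lie on the same copy within distance $\ell$.

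\begin{lemma}\label{lem:upper}
Let the constraints lie between $\Gamma_{k_*}$ and $\Gamma_{k+1}$, and let $\cE$ be $\ell$-acyclic, with $\tau_{k_*}/10\le\ell\le\tau_k$. Let $\cE_0\subset\cE$ be such that, on each copy, its endpoints are at distance at least $\gl w_0$ from each other and from the ends of the chain. Then
\[
\bQ\Big(\bigcap_{e\in\cE_0}F_e^{w_0}\cap\bigcap_{e\in\cE\setminus\cE_0}C_e\Big)\le C(D\ell)^{-2\nu}\,\beta^{|\cE\setminus\cE_0|}\prod_{e\in\cE_0}\bar u_e .
\]
\end{lemma}

\begin{proof}
By comparison, applied to slightly larger windows, we may work at level $k_*-2$. Place a gap of length $\lfloor\ell/3\rfloor$ midway between any two consecutive clusters of endpoints. Each pair $e$ confines an integer combination of $x$ and of the gap displacements to a set determined by the other frames. The volume of this set is $|A_e^{w_0}|$ for $e\in\cE_0$, and $O(\beta)$ otherwise.

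As $\cE$ is a forest, these combinations are linearly independent. So we can select $\nu$ gaps which, together with $x$ if there is a cross pair, give a nonzero integer determinant. Integrating over these variables first, we get the bound
\[
C\beta^{|\cE\setminus\cE_0|}\,\bE\Big[\prod_G\|f_G\|_\infty\prod_{e\in\cE_0}|A_e^{w_0}|\Big].
\]
By part (d) of Hypothesis~\ref{hyp}, $\|f_G\|_\infty\le C(D\ell)^{-2}(1+U_G)$ with $\bE U_G\le T^{-A}$. In a term containing some $U_G$ we use $|A_e^{w_0}|\le C\beta\le CT^2\bar u_e$ and cut between the gaps. Such a term is at most $T^{C-A}$ times the desired bound.

It remains to show that $\bE\prod|A_e^{w_0}|\le C\prod\bar u_e$. We descend level by level. At level $h$, group the endpoints by joining those at distance less than $\tau_{h+1}/2$. By mixing, the $w_0$-neighborhoods of different groups are independent up to $T^{-A}$ in total variation. By comparison, the law of each group is at most $1+\delta$ times its law at level $h-1$, plus a measure of mass $T^{-A}$. At level $k-k_0$ all groups are single points, and screening replaces their laws by marginals of $\bP_\Z^{k-k_0}$. Hence the expectation is at most $2\prod u_e^{k-k_0}+CT^{-A}\beta^{|\cE_0|}$.
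\end{proof}

The next lemma removes all constraints except those close to a contact. Let $\cE$ be one of the following: a self pair with range in $(\tau_k,\tau_{k+1}]$; a cross pair; one of each; or two cross pairs with $|e-e'|_\infty>\tau_k$. In each case $\cE$ is $\tau_k/10$-acyclic.

\begin{lemma}\label{lem:reduce}
Let the constraints $\Gamma$ lie between $\Gamma_k$ and $\Gamma_{k+1}$. Suppose that on each copy the endpoints of $\cE$ are at distance at least $s$ from each other and from the ends. Let $\cN$ be a set of cross pairs, and let $E$ be the event that all pairs of $\cE$ are in contact and none of $\cN$ is. Suppose that, among the pairs of the same kind within distance $w$ of any $e\in\cE$, those in $\Gamma\cup\cN$ are exactly those preceding $e$. Let $0\le\Phi\le1$. If $\cE$, $\cN$ and $\Phi$ involve only windows of length $C\tau_{k+1}$, then
\[
\bQ^\Gamma(\Phi;E)=\bQ^{k_*}\Big(\Phi;\bigcap_{e\in\cE}F_e^w\Big)+O\Big(\delta\varrho^{-4\nu}\prod_{e\in\cE}\bar u_e\Big).
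\]
\end{lemma}

\begin{proof}
Let $\Gamma'$ be obtained by deleting the pairs of $\Gamma\setminus\Gamma_{k_*}$ that meet the $\tau_{k+1}$-neighborhoods of the windows. As in Lemma~\ref{lem:comp}, $\bQ^\Gamma(\Phi;E)=(1+O(\delta))\bQ^{\Gamma'}(\Phi;E')$, where $E'$ is the part of $E$ on which no deleted pair is in contact.

We have $E'\subset\bigcap F_e^w\subset\bigcap F_e^{w_0}$. By Lemma~\ref{lem:upper}, the last event has measure $O(\varrho^{-4\nu}\prod\bar u_e)$. On $\bigcap F_e^w\setminus E'$ there is one more contact $e'$, either deleted or in $\cN$, which is not within distance $w$ of a pair of $\cE$ of the same kind. If $e'$ is a self pair, its range exceeds $\tau_{k_*}$. So $\cE\cup\{e'\}$ is $\tau_{k_*}/10$-acyclic. Summing the bound of Lemma~\ref{lem:upper} over $e'$ gives at most
\[
C\tau_{k+1}^2\,\beta\,(D\tau_{k_*})^{-2\nu-2}\prod\bar u_e\le\gl^{7000}\,T^{-1/2}\varrho^{-4\nu}\prod\bar u_e\le\delta\varrho^{-4\nu}\prod\bar u_e .
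\]
Finally, screening replaces $\Gamma'$ by $\Gamma_{k_*}$. By Lemma~\ref{lem:upper} with $\cE_0=\emptyset$, the error is at most $T^{C-c\gl}\varrho^{-4\nu}\beta^{|\cE|}$.
\end{proof}

Apply this lemma to a single cross pair. It shows that $u_e^k$ and $u_e^{k+1}$ are within $O(\delta\bar u_e)$ of $\bE_\Z^{k_*}\otimes\bE_\Z^{k_*}|A_e^w|$, and that the same holds for all intermediate memories and windows. By induction from \eqref{eq:early} it follows that
\begin{equation}\label{eq:slow}
u_e^k+\beta T_k^{-2}\ \text{ changes by a factor $1+O(\delta)$ at each level.}
\end{equation}
Indeed, if this holds for the previous $k_0$ levels, then $\bar u_e\le2(u_e^k+\beta T^{-2})$, and so it holds for the next one. In particular the means of $\bar u$ over squares of side $s$ are $O(\beta/D^2)$.

\begin{lemma}\label{lem:gauss}
Let $t_0<\dots<t_n$, with $n\le3$ and $t_n-t_0\le C\tau_{k+1}$, be at distance at least $s$ from each other and from the ends of $I$. Let $\zeta$ denote the frames in the $w$-neighborhoods of these points, and let $\bP^\otimes$ be the product of the marginals of $\bP_\Z^{k_*}$ on these neighborhoods. Put $J_j:=(t_{j-1},t_j]$ and $y_j:=X_{J_j}$. Then
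\[
\Big|\bP_I^{k_*}(\dd\zeta,\dd y)-\bP^\otimes(\dd\zeta)\prod_jg_{V_k(J_j)}(y_j)\,\dd y\Big|
\le\big(\gl^{-7}\bP^\otimes+\mathbf N\big)(\dd\zeta)\prod_j\frac{\dd y_j}{\varrho^4(1+|y_j|/\varrho)^7},
\]
where $\mathbf N$ is a measure of mass at most $T^{C-A}$.
\end{lemma}

\begin{proof}
Let $G_j$ be the gaps between the neighborhoods. Given $\zeta$, the density of $y$ is $\prod_jf_{G_j}(y_j-z_j)$, where $z_j(\zeta):=X_{J_j\setminus G_j}$. By mixing and screening, the law of $\zeta$ is within $T^{-A}$ of $\bP^\otimes$.

Suppose first that all $|y_j|\le\gl\varrho$. By $H_{k_*}$(c), all $|z_j|\le\gl\sqrt{Dw}$ outside an event of probability $O(\gl^{-p})$. Such a shift is $O(\gl^{-94}\sqrt{Ds})$. The relative error in $H_{k_*}$(d) is $O(\gl^{-110})$. Products of its exceptional parts have mean at most $T^{C-A}$, as one sees by cutting at the points $t_j$. So the two conditional densities differ by at most
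\[
C(Ds)^{-2n}\big(\gl^{-94}+U(\zeta)\big),\qquad\bE U\le T^{C-A}.
\]
This suffices, since $(Ds)^{-2n}\le C\gl^{60}\varrho^{-4n}$ and $\prod_j(1+|y_j|/\varrho)^7\le C\gl^{21}$.

For the other values of $y$ we bound the two measures separately. The Gaussian one is negligible, its standard deviations being $O(\varrho')$ with $\varrho':=\gl^{1/2}\varrho$. For the other one, cut at the ends and in the middle of each gap. The displacement of each half has density $O((Ds)^{-2})$ and $L^p$ norm $O(\varrho')$. So the sum of two halves has density at most $C(Ds)^{-2}(1+|\cdot|/\varrho')^{-p}$. Now
\[
(1+|y_j-z_j|/\varrho')^{-p}\le(1+|y_j|/\varrho')^{-p/3}(1+|z_j|/\varrho')^{p/3},
\]
and the product over $j$ of the last factors has bounded mean. Since some $|y_j|$ exceeds $\gl^{1/2}\varrho'$ and $\gl^{p/6}\ge T^{5A}$, this contribution can be put into $\mathbf N$.
\end{proof}

\subsection{The flow equations}
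For a self pair $e=(i,j)$ let $V_k(e):=V_k((i,j])$. For two cross pairs $e=(i,j)$ and $e'=(i',j')$, let $V_k(e,e')$ be the sum of the values of $V_k$ on the interval between $i$ and $i'$ and on the interval between $j$ and $j'$. Let
\[
\cR_k(e):=\{e'\prec e:\ \tau_k<|e'-e|_\infty\le\tau_{k+1}\}.
\]

\begin{proposition}\label{prop:flow}
For $|I|\ge T^2\tau_{k+1}$ and for every cross pair $e$,
\begin{align}
V_{k+1}(I)-V_k(I)&=\sum_{e'\subset I,\ \tau_k<|e'|\le\tau_{k+1}}\frac{u_{e'}^k}{4\pi^2V_k(e')}+O\Big(\frac{D|I|}{\gl T}\Big),\label{eq:F1}\\
u_e^{k+1}-u_e^k&=-\sum_{e'\in\cR_k(e)}\frac{u_e^k\,u_{e'}^k}{4\pi^2V_k(e,e')^2}+O\Big(\frac{\bar u_e}{\gl T}\Big),\label{eq:F2}\\
\log\chi(\Gamma_{k+1})&\le\log\chi(\Gamma_k)+K^3\,\frac{\log\gl}{T}.\label{eq:F3}
\end{align}
\end{proposition}

\begin{proof}
Recall that $g_V(0)=(2\pi V)^{-2}$ and $\beta/D^4=1/T$. Call a configuration of one or two pairs {\sl generic} if, on each copy, the endpoints are at distance at least $s$ from each other and from the ends. For generic configurations we apply Lemma~\ref{lem:reduce} and then Lemma~\ref{lem:gauss}. The sets $A^w_e$ are bounded, so integrating a Gaussian density over one of them gives its volume times the value at the origin, with a negligible error. Under $\bP^\otimes$ the volumes attached to different pairs are independent, with means $u_e^k+O(\delta\bar u_e)$. The measure $\mathbf N$ is harmless because $\beta\le T^2\bar u_e$.

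\smallskip
{\sl Step 1: loop formation.} For a generic self pair $e\in\Gamma_{k+1}\setminus\Gamma_k$, this procedure gives
\begin{equation}\label{eq:loop}
\bP_I^{\Gamma(e)}(C_e)=\frac{u_e^k}{4\pi^2V_k(e)^2}+O(\gl^{-7}\varrho^{-4}\bar u_e).
\end{equation}

We record two sums that will control the errors. Over a square of side $C\tau_{k+1}$,
\begin{equation}\label{eq:sum1}
\sum\gl^{-7}\varrho^{-4}\bar u_e=O(\gl^{-5}/T).
\end{equation}
Inside such a square, the non-generic pairs will lie within distance $O(s)$ of boundedly many lines. For them Lemma~\ref{lem:upper} gives the weight $\varrho^{-4}\bar u_e$, except within distance $\gl w_0$ of the lines, where it gives $\varrho^{-4}\beta$. Their total weight is at most
\begin{equation}\label{eq:sum2}
C\tau_{k+1}\varrho^{-4}\big(s\beta/D^2+\gl w_0\beta\big)=O(\gl^{-9}/T).
\end{equation}

\smallskip
{\sl Step 2: proof of \eqref{eq:F3}.} We sum the logarithms of the factors \eqref{eq:ratio}. Pairs farther than $L\tau_{k+1}$ from the junction contribute $O(T^{-A})$, as in Lemma~\ref{lem:crude}. Among the others, those with an endpoint within $s$ of the junction or of an end are covered by \eqref{eq:sum2}. For the remaining pairs inside $I_1$ or $I_2$, the main terms of \eqref{eq:loop} cancel and \eqref{eq:sum1} applies. By \eqref{eq:U} and part (a) of Hypothesis~\ref{hyp}, the main terms of the pairs crossing the junction add up to at most $\frac12K^3T^{-1}\log\gl$.

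\smallskip
{\sl Step 3: proof of \eqref{eq:F1}.} By \eqref{eq:near}, the pairs within $2L\tau_{k+1}$ of the ends of $I$ contribute $O(D\tau_{k+1})=O(D|I|/T^2)$. For any other $e=(i,j)$, take $W$ as in \eqref{eq:near}. By \eqref{eq:tail} we may truncate $|X_W|^2$ at $\gl^4\varrho^2$ on $C_e$. Apply Lemma~\ref{lem:gauss} with the points $i$, $j$ and the two ends of $W$. On $C_e$ the middle displacement is bounded, while the two outer ones are unconstrained. Hence
\[
\bE\big[|X_W|^2;C_e\big]=4\big(V_k(W)-V_k(e)\big)\frac{u_e^k}{4\pi^2V_k(e)^2}+O(\gl^{-6}\varrho^{-2}\bar u_e).
\]
Comparison with level $k_*$ and the moment bounds give $\bE|X_W|^2=4V_k(W)+O(\gl^{-6}\varrho^2)$. Together with \eqref{eq:loop} and \eqref{eq:near}, this yields
\[
\cov(|X_I|^2,\mathbf 1_{C_e})=-\frac{4u_e^k}{4\pi^2V_k(e)}+O(\gl^{-6}\varrho^{-2}\bar u_e).
\]
Insert this in \eqref{eq:add}. The errors add up to $O(\gl^{-5}D|I|/T)$.

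\smallskip
{\sl Step 4: proof of \eqref{eq:F2}.} We work on a long interval, which increases to $\Z$ at the end. First we raise the memory on each copy, keeping the window equal to $\tau_k$. Adding a self pair $e'$ changes $\bQ(F_e^{\tau_k})$ by
\begin{equation}\label{eq:self}
-\frac{\bQ(F_e^{\tau_k}\cap C_{e'})-\bQ(F_e^{\tau_k})\,\bP(C_{e'})}{1-\bP(C_{e'})}.
\end{equation}
Say that $e'$ is on the first copy, and let $e=(i,j)$. By mixing, the pairs $e'$ farther than $L\tau_{k+1}$ from $i$ contribute $O(T^{-A}\beta)$ in total. For the other generic ones, both terms in the numerator equal
\[
\frac{u_e^k\,u_{e'}^k}{4\pi^2V_k(e')^2}+O(\gl^{-7}\varrho^{-4}\bar u_e\bar u_{e'}).
\]
If $i$ lies inside $e'$, we use here that the convolution of two Gaussians is Gaussian, and the additivity of $V_k$. By \eqref{eq:sum1} and \eqref{eq:sum2}, the sum of \eqref{eq:self} over $e'$ is $O(\gl^{-5}\bar u_e/T)$.

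Next we raise the window. Split $F_e^{\tau_k}\setminus F_e^{\tau_{k+1}}$ according to the first pair $e'\in\cR_k(e)$ that is in contact. If $\{e,e'\}$ is generic and $e'$ is at distance at least $s$ from the boundary of $\cR_k(e)$, then Lemma~\ref{lem:reduce} applies to this event. The two contacts force the displacements along the two copies to agree up to $O(1)$. So by Lemma~\ref{lem:gauss}, applied to each copy, the event has measure
\[
u_e^k\,u_{e'}^k\,g_{V_k(e,e')}(0)+O(\gl^{-7}\varrho^{-4}\bar u_e\bar u_{e'}).
\]
If $e'$ is merely at distance $\gl w_0$ or more from the boundary, the event still implies $F_{e'}^{w_0}$. So \eqref{eq:sum2} covers all the remaining $e'$, on both sides of \eqref{eq:F2}. We conclude with \eqref{eq:sum1}.
\end{proof}

\subsection{The maximum principle}\label{sec:max}
We follow the flow along a sparse sequence of levels: the first one is $h=\gl_0$, and the successor of $h$ is $h':=h+\gl_h^2$. Put $\ell_h:=\tau_{h+\gl_h}$ and $\Delta:=\log(\tau_{h'}/\tau_h)$. Let $D_h(J):=V_h(J)/|J|$, and let $u_h(S)$ be the mean of $u^h$ over a rectangle $S$. Define
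\[
D_h^+:=\sup D_h(J),\qquad D_h^-:=\inf D_h(J),\qquad u_h^+:=\sup u_h(S),\qquad u_h^-:=\inf u_h(S),
\]
over the intervals and rectangles whose sides are all at least $\ell_h$. By the induction hypothesis, $D_h^\pm$ are of order $D$ and $u_h^+=O(\beta/D^2)$.

Suppose that $h'\le k+1$. Sum \eqref{eq:F1} and \eqref{eq:F2} from $h$ to $h'$, and make three simplifications. Replace $u^k$ and $V_k$ by $u^h$ and $V_h$, using \eqref{eq:slow} and Lemma~\ref{lem:crude}. Drop the first $\gl+1$ of the $\gl^2$ levels. Finally, replace $u_e^h$ by $u_h(S_e)$, where $S_e$ is the square containing $e$ in a fixed grid of mesh $\ell_h$. This is allowed since, by additivity, the denominators now vary by a factor $1+O(1/\gl)$ on such a square. For $J$ and $S$ with sides at least $\ell_{h'}$ we obtain
\begin{align}
D_{h'}(J)&=D_h(J)+\frac1{|J|}\sum_{\substack{e\subset J\\ \gl\ell_h<|e|\le\tau_{h'}}}\frac{u_h(S_e)}{4\pi^2|e|\,D_h(e)}+O\Big(\frac{D\Delta}{\gl T}\Big),\label{eq:G1}\\
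u_{h'}(S)&=u_h(S)-\frac1{|S|}\sum_{e\in S}\sum_{\substack{e'\prec e\\ \gl\ell_h<|e'-e|_\infty\le\tau_{h'}}}\frac{u_h(S_e)\,u_h(S_{e'})}{4\pi^2V_h(e,e')^2}+O\Big(\frac{\beta\Delta}{D^2\gl T}\Big).\label{eq:G2}
\end{align}

The following facts hold up to errors of relative order $1/\gl$.
\begin{itemize}
\item For a fixed range, the mean of $D_h(e)$ over $e\subset J$ is $D_h(J)$, by additivity. The sum of $1/|e|$ over the ranges is $\Delta$.
\item For fixed $e'-e$, the means of $u_h(S_e)$ and of $u_h(S_{e'})$ over $e\in S$ are $u_h(S)$.
\item $V_h(e,e')$ lies between $D_h^-|e'-e|_1$ and $D_h^+|e'-e|_1$. The sum of $|e'-e|_1^{-2}$ over $e'$ is $2\Delta$, since $2r$ of the points at $\ell^1$ distance $r$ from $e$ precede $e$.
\end{itemize}
Dropping the index $h$, we have for $z\in[D^-,D^+]$ and $x,y\in[u^-,u^+]$
\begin{gather*}
\frac1{D^-}-\frac{z-D^-}{(D^-)^2}\le\frac1z\le\frac1{D^+}+\frac{D^+-z}{(D^-)^2},\\
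(u^+)^2-u^+(2u^+-x-y)\le xy\le(u^-)^2+u^+(x+y-2u^-).
\end{gather*}
These bounds are affine, so they can be averaged. For instance \eqref{eq:G1} gives
\[
D_{h'}(J)\le D_h(J)+\frac{\Delta u^+}{4\pi^2}\Big(\frac1{D^+}+\frac{D^+-D_h(J)}{(D^-)^2}\Big)+O\Big(\frac{D\Delta}{\gl T}\Big).
\]
Since $\Delta u^+/(D^-)^2=O(\Delta/T)$ is small, the right side increases with $D_h(J)$, which we may therefore replace by $D^+$. The same monotonicity holds in the other three cases. Up to the error terms of \eqref{eq:G1} and \eqref{eq:G2}, we get
\begin{equation}\label{eq:max}
\begin{aligned}
D_{h'}^+&\le D^++\frac{\Delta\,u^+}{4\pi^2D^+},&\qquad u_{h'}^+&\le u^+-\frac{\Delta\,(u^+)^2}{2\pi^2(D^+)^2},\\
D_{h'}^-&\ge D^-+\frac{\Delta\,u^-}{4\pi^2D^-},&\qquad u_{h'}^-&\ge u^--\frac{\Delta\,(u^-)^2}{2\pi^2(D^-)^2}.
\end{aligned}
\end{equation}
The upper quantities thus form a closed system, and so do the lower ones. As in \eqref{eq:ode}, the main terms cancel in the product $uD^2$:
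\[
u_{h'}^+(D_{h'}^+)^2\le u_h^+(D_h^+)^2+\frac{C\beta\Delta}{\gl T},\qquad
u_{h'}^-(D_{h'}^-)^2\ge u_h^-(D_h^-)^2-\frac{C\beta\Delta}{\gl T}.
\]
Since $\Delta$ is the increment of $T$, the sum of $\Delta/(\gl T)$ over all steps is $O(\beta^\gamma)$, which tends to zero with $a$. By \eqref{eq:early} there are therefore $c_1,c_2>0$, {\sl depending only on $q_\pm$}, such that
\begin{equation}\label{eq:inv}
c_1\beta\le u_h^-(D_h^-)^2\le u_h^+(D_h^+)^2\le c_2\beta
\end{equation}
at all levels $h\le k+1$ of the sparse sequence. By \eqref{eq:max}, at each step $(D^+)^4$ then grows by at most $c_2\beta\Delta$, and $(D^-)^4$ grows by at least $c_1\beta\Delta/20$. Hence the ratios $D_h^\pm/(\beta T_h)^{1/4}$ and $u_h^\pm D^2/\beta$ are bounded above and below by constants depending only on $q_\pm$. We choose $K$ so that they lie in $[2/K,K/2]$.

We can now close the induction. If $k+1>3\gl_0^2$, take the last level $h$ of the sparse sequence with $h+\gl_h\le k-9$. Then $k+1-h\le2\gl^2$. So Lemma~\ref{lem:crude} and \eqref{eq:slow} give \eqref{eq:U} and the variance bounds of $H_{k+1}$(a). Summing \eqref{eq:F3} gives $\chi(\Gamma_{k+1})\le2(\beta T)^{2K^3}\le T^{C_0}$, with $C_0:=2K^3+1$. Lemma~\ref{lem:clt} provides the rest. Thus $H_k$ holds for every $k$ in $d=4$ as well.

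\section{The invariance principle}\label{sec:end}

\subsection{Proof of Theorem~\ref{th:main}}
Self-avoidance depends only on the relative rotations. Hence, if $\tau_k<N\le\tau_{k+1}$, the law $\bP_N^\go$ has density $q(\go_1^{-1}R^{-1}\gp_1)\le q_+$ with respect to $\bP^{k+1}_{[1,N]}$, and $V^\go(n)=V_{k+1}([1,n])$ for $n\le N$. For $k\ge2$, Lemma~\ref{lem:crude} gives
\begin{equation}\label{eq:final}
V^\go(n)=V_{k-2}([1,n])+O(\delta Dn),\qquad n\le N.
\end{equation}
So \eqref{eq:main} follows from $H_{k-2}$(a). For $N\le\tau_2$ we compare with $V_0$ instead.

For the second claim take any sequence of triples $(N,\go,R)$ with $N\to\infty$, so that $T$ and $\gl$ diverge. By \eqref{eq:final} and $H_{k-2}$(a,b), along a subsequence the clocks $V^\go(Nt)/V^\go(N)$ converge uniformly to an increasing Lipschitz function $\vartheta$. It suffices to show that the rescaled chain converges to $B\circ\vartheta$.

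By comparison, $\bP^{k+1}_{[1,N]}$ and $\bP^{k-2}_{[1,N]}$ are within $O(\delta)$ in total variation, so we may use the latter. By $H_{k-2}$(d), each macroscopic increment is asymptotically Gaussian with the right variance, conditionally on $\gp_1$ and on all earlier frames. This identifies the finite-dimensional limits. Finally, divide $[0,1]$ into $m$ equal parts. By $H_{k-2}$(c), for large $N$ the probability of an oscillation larger than $\gep$ in one of them is at most $C\gep^{-p}m^{1-p/2}$. This gives tightness.\qed

\subsection{Proof of Theorem~\ref{th:quenched}}
Extend $\go$ to a two-sided stationary sequence. By Theorem~\ref{th:main} it suffices to find the almost sure asymptotics of $V^\go(N)$. By $H_k$(b) and the subadditive ergodic theorem, $V_k([1,n])/n$ converges almost surely and in mean to a constant $D_k^*$. Moreover $D_0^*=\sigma_0^2$, by the computation of the limiting covariance in \cite[Section~2.3]{CGG}.

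If $d\ge5$, Lemma~\ref{lem:crude} gives $|V^\go(n)-V_k([1,n])|\le n\sum_{h\ge k}\gep_h$. So $V^\go(n)/n$ converges to $\sigma^2:=\lim_kD_k^*$, and $|\sigma^2-\sigma_0^2|\le\sum_k\gep_k$. This proves part (1).

Let $d=4$, and let $h$ belong to the sparse sequence of \S\ref{sec:max}. By screening, up to an error $T^{-A}\beta$, the quantity $u^h_{(i,j)}$ depends only on the values of $\go$ within $\tau_{h+1}$ of $i$ and of $j$. Let $u_h^*$ be the mean of $u^h_{(i,j)}$ when the two copies are given independent backbones. By screening and absolute regularity, $\bbE u_h(S)\to u_h^*$ as the sides of $S$ diverge.

We claim that, if $J$ and $S$ have sides at least $\ell_h$, then each of the estimates
\begin{equation}\label{eq:conc}
D_h(J)=D_h^*\big(1+O(1/\gl)\big),\qquad u_h(S)=u_h^*\big(1+O(1/\gl)\big)
\end{equation}
fails with probability at most $T^{-10}$, provided that $T$ exceeds a constant depending on the mixing rate. Indeed, by additivity, $D_h(J)$ is within $O(D/\gl)$ of the average of $D_h$ over consecutive blocks of length $\tau_{h+1}$. Both quantities are thus close to averages of functions of $\go$ that are local at scale $\tau_{h+1}$ and bounded by $CT$ times their mean. In the first two moments of these averages, the terms with two indices within $(\ell_h\tau_{h+1})^{1/2}$ form a fraction $O((\tau_{h+1}/\ell_h)^{1/2})$. In the other terms, absolute regularity makes the pieces of $\go$ independent up to $O(\ell_h^{-c/2})$. Both errors decay faster than any power of $T$, and Chebyshev's inequality proves the claim.

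Take expectations in \eqref{eq:G1} and \eqref{eq:G2}, and let $J$ and $S$ grow. Using \eqref{eq:conc}, and the deterministic bounds of \S\ref{sec:max} on the exceptional events, we obtain
\[
D_{h'}^*=D_h^*+\frac{\Delta\,u_h^*}{4\pi^2D_h^*}\big(1+O(1/\gl)\big),\qquad
u_{h'}^*=u_h^*-\frac{\Delta\,(u_h^*)^2}{2\pi^2(D_h^*)^2}\big(1+O(1/\gl)\big).
\]
The increments of $u_h^*(D_h^*)^2$ are $O(\beta\Delta/(\gl T))$, hence summable. Its limit $\Xi$ is positive by \eqref{eq:inv}. The first equation then gives
\[
(D_h^*)^4\sim\frac{\Xi}{\pi^2}\log\tau_h .
\]

For $\ell_h\le N\le\ell_{h'}$, Lemma~\ref{lem:crude} gives $V^\go(N)=V_h([1,N])+O(\gl^2\delta DN)$. Apply \eqref{eq:conc} along a geometric progression of values of $N$ with ratio $1+1/T$, which has at most $T^2$ terms in this range. Interpolate by additivity. Since $T_h\ge h$, the Borel--Cantelli lemma gives, almost surely,
\[
V^\go(N)\sim\sigma^2N(\log N)^{1/4},\qquad\sigma^8=\Xi/\pi^2 .
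\]

Finally, fix the law of $\go$ and let $a\to0$. Then \eqref{eq:conc} holds from the first level $h=\gl_0$ on, and the total change of $u_h^*(D_h^*)^2$ is $O(\beta^{1+\gamma})$. By \eqref{eq:early}, $\Xi\sim u_0\sigma_0^4$. With \eqref{eq:u0}, this is \eqref{eq:amplitude}.\qed

\appendix
\section{The ideal chain}\label{app}

We collect the facts used at level $0$. Constants here depend only on $d$, $q_\pm$ and, for the $p$-th moment, on $p$.

\smallskip
{\sl Mixing and moments.} The frames form a Markov chain whose transition densities lie in $[q_-,q_+]$, in both directions of time. Clearly $Z_I=1$, so $\chi(\Gamma_0)=1$. The kernel $\kappa_G$ is a transition density over $|G|+1$ steps, and Doeblin's argument gives $\kappa_G=1+O(e^{-c|G|})$. Since $\tau_0\gg\log T_0$, the set $\Gamma_0$ is $\tau_0$-mixing. The conditional means of future bonds decay exponentially. So $X_n$ is a martingale with bounded increments plus a bounded term, as in \cite[Section~2.4]{CGG}. Hence $V_0(J)\le C|J|$ and, by Burkholder's inequality, $\bE(X_J^*)^p\le C|J|^{p/2}$.

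\smallskip
{\sl Densities.} Given the frames of one parity, the others are independent, with densities at least $(q_-/q_+)^2$. This gives $V_0(J)\ge c|J|$, as well as the first of the bounds
\begin{equation}\label{eq:ideal}
|\widehat{f_J}(\xi)|\le e^{-c|J|\min(1,|\xi|^2)},\qquad\|f_J\|_\infty\le C\qquad(|J|\ge3).
\end{equation}
The second one holds because three consecutive frames have a bounded conditional density, and so does the sum of three independent uniform unit vectors.

\smallskip
{\sl Contacts.} A unit vector with bounded density falls in a given slab of width $r$ with probability $O(r)$. Hence a bond that starts at distance at least $\sqrt a$ from a given segment comes within $a$ of it with probability $O(\sqrt a)$: its direction has to be within $O(\sqrt a)$ of a fixed plane. For the same reason, if $j\ge i+2$, bond $j$ starts within $\sqrt a$ of bond $i$ with probability $O(\sqrt a)$. Thus $\bP(C_e)\le C\sqrt a=C\pi_0$ for every pair $e$.

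Now let $d=4$. For distinct cross pairs $e$ and $e'$,
\begin{equation}\label{eq:u0}
u_0:=\bQ(C_e)=\tfrac83a^2+O(a^3),\qquad\bQ(C_e\cap C_{e'})\le C\beta\pi_0 .
\end{equation}
Indeed, the $a$-neighborhood of the parallelogram spanned by $v$ and $v'$ has volume $\pi a^2|v\wedge v'|+O(a^3)$, and $\bE|v\wedge v'|=8/(3\pi)$ for independent uniform unit vectors in $\R^4$. For the second bound say that $i'>i$; the other cases are symmetric. Condition on the second copy and on the frames before $i'$. The translations $x$ that realize $C_e$ and bring bond $j'$ within $\sqrt a$ of the start of bond $i'$ form a set of volume $O(a^2\sqrt a)$. For every other translation realizing $C_e$, the contact $C_{e'}$ has conditional probability $O(\sqrt a)$.

\end{document}
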